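\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={5.9in,8.3in},centering]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\subjclass[2020]{Primary 37C83, Secondary 37J40, 37E40}
\keywords{billiard map, convex caustic, splitting of separatrices, Newton method}

\title{Convex caustics with flat sides in analytic billiards}
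\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that real analytic convex billiard tables having a convex caustic
with straight sides are dense. The corresponding invariant curve is not
differentiable, and consists of unsplit separatrices of a hyperbolic periodic
orbit. We also construct non-circular analytic tables with a caustic on which
the billiard acts as a shift of arclength. The two results answer questions of
Arnold and Bialy.
\end{abstract}

\maketitle

\section{Introduction}

Consider a convex billiard table in the plane, described by its
$2\pi$-periodic support function $h$. We always assume that the curvature is
positive:
\begin{equation}\label{eq:A1}
  h+h''>0. \tag{A1}
\end{equation}
Let $\cA_\sigma$ be the space of bounded $2\pi$-periodic holomorphic functions
on $\{|\Im z|<\sigma\}$ that are real on $\R$, with the supremum norm
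$\|\cdot\|_\sigma$. The table is analytic if $h$ belongs to some $\cA_\sigma$.
A set of analytic tables is open if its intersection with every $\cA_\sigma$
is open.

Put $\mathbf n(\phi)=(\cos\phi,\sin\phi)$, and let $(\phi,p)$ denote the line
$\{X: X\cdot\mathbf n(\phi)=p\}$, oriented by $\mathbf n'(\phi)$. A
\emph{convex caustic} is a convex body with non-empty interior, lying inside
the table, whose supporting lines are reflected into supporting lines.
Equivalently, the graph of its support function $p(\phi)$ is invariant under
the billiard map. A jump of $p'$ corresponds to a straight side of the caustic.

Arnold and Bialy (\cite[Question 3]{AB}) asked how irregular a convex caustic
can be when the table is regular. They constructed $C^2$ tables with
non-smooth convex caustics, following an example of Fetter (\cite{Fet}). For
analytic tables, the constructions known to us all give an analytic support
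function. They are KAM theory (\cite{Laz}), the string construction applied to
an analytic support function, and the rational caustics of \cite{KZ}.

A jump of $p'$ would occur if the separatrices of a hyperbolic periodic orbit
coincided. In the $C^\infty$ category, separatrices can be joined by a
localized perturbation; see \cite{BT} for area-preserving maps and \cite{PME}
for billiards. No such perturbation exists in the analytic category, and the
known results there point in the opposite direction. Ushiki (\cite{Ush})
showed that automorphisms of $\C^2$ have no saddle connections. Delshams and
Ram\'irez-Ros (\cite{DR}) showed that non-trivial symmetric entire
perturbations of an ellipse split its separatrices. Baldom\'a, Florio, Leguil
and Seara (\cite{BFLS}) proved that for a generic analytic table, all
homoclinic points of all maximizing periodic orbits are transverse. We show
that a dense set of analytic tables nevertheless has caustics made of
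separatrices.

To state the result, recall from \cite{BM} that the billiard map
$(\phi_1,p_1)\mapsto(\phi_2,p_2)$ is given by $p_1=-\partial_1S_h$,
$p_2=\partial_2S_h$, where
\[
  S_h(\phi_1,\phi_2)=2h(\psi)\sin\delta,\qquad
  \psi=\frac{\phi_1+\phi_2}{2},\quad
  \delta=\frac{\phi_2-\phi_1}{2}\in(0,\pi).
\]
Here $\mathbf n(\psi)$ is the outer normal at the reflection point and $\delta$
is the angle of reflection. The function $S_h$ is linear in $h$, and
$\partial_{12}S_h=\frac12(h+h'')(\psi)\sin\delta$.

We call a convex caustic of an analytic table \emph{periodic} if its support
function $p_0$ is analytic, $p_0+p_0''>0$, and the induced map $g$ of the angle
$\phi$ satisfies $g^q=\id+2\pi m$, with $m,q$ coprime and $0<m/q<1/2$. Given a
perturbation $h_1$ of the table, we consider the resonant potential
(cf.\ \cite{RR})
\[
  W(\phi)=\sum_{j=0}^{q-1}S_{h_1}\bigl(g^j(\phi),g^{j+1}(\phi)\bigr)
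\]
and the condition
\begin{equation}\label{eq:A2}
  \text{$W$ attains its maximum on only one $g$-orbit, and $W''<0$ there.}
  \tag{A2}
\end{equation}

\begin{thm}\label{thm:main}
\begin{enumerate}
\item The tables having a convex caustic with straight sides are dense in the
space of analytic tables. In particular, every smooth table is a $C^\infty$
limit of analytic tables with such a caustic.
\item Let $h_0$ be an analytic table with a periodic caustic of rotation number
$m/q$, let $h_1$ be analytic and satisfy \eqref{eq:A2}, and let $N\ge6$. There
are $\sigma,C>0$ such that for every small $\eps>0$ there is a table
$h\in\cA_\sigma$ with
\[
  \|h-h_0-\eps^2h_1\|_\sigma\le C\eps^N,
\]
which has a convex caustic of rotation number $m/q$ bounded by $q$ segments and
$q$ analytic arcs of positive curvature. The lines containing the segments form
a hyperbolic periodic orbit. The tangent lines of each arc form a branch of
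both its stable and its unstable manifold.
\end{enumerate}
\end{thm}

Our second result gives a positive answer to \cite[Question 4]{AB}.

\begin{thm}\label{thm:arc}
There is a non-circular analytic table with an analytic convex caustic of
positive curvature that has the following property. The two tangents to the
caustic from a point of the boundary of the table cut off an arc whose length
does not depend on that point.
\end{thm}

\begin{rmk}
The caustics of Theorem~\ref{thm:main} are $C^1$ curves whose curvature jumps.
Corners cannot be produced by hyperbolic orbits in an analytic table, see
Proposition~\ref{prop:corner}. We do not know whether an analytic table can
have a non-differentiable invariant curve of irrational rotation number.
\end{rmk}

We describe a separatrix by a sequence of functions $\phi=(\phi_j(s))_{j\in\Z}$
satisfying
\begin{equation}\label{eq:chain}
  \phi_{j+q}(s)=\phi_j(s+\lambda)+2\pi m,
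\end{equation}
where $e^{\lambda}$ is the multiplier of the periodic orbit. The sequence must
approach the periodic orbit as $s\to\pm\infty$, and solve
\begin{equation}\label{eq:EL}
  E_j(h,\phi):=\partial_2S_h(\phi_{j-1},\phi_j)
  +\partial_1S_h(\phi_j,\phi_{j+1})=0.
\end{equation}
Averaging gives an approximate solution for the table $h_0+\eps^2h_1$, with
$\lambda$ of order $\eps$. We correct it by Newton's method. Each step first
changes $h$ so that the linearized equation becomes solvable, and then solves
that equation with the identity of Levi and Moser (\cite{LM}). A two-part step
of this kind is used by Kaloshin and Zhang (\cite{KZ}) for curves of periodic
points, where the obstruction is a finite average. Here the obstruction is a
Melnikov function, given by an infinite sum, and it must be cancelled by a
function that is analytic across the saddles. We do this with a Cauchy integral
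over two short arcs in the complex domain, which move from one step to the next.

The paper is organized as follows. Section~\ref{sec:basic} contains the
algebraic identities. The approximate separatrix is constructed in
Section~\ref{sec:approx}, and the Melnikov operator is inverted in
Section~\ref{sec:inverse}. Section~\ref{sec:newton} contains the iteration and
the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:arc} is proved in
Section~\ref{sec:arc}, which is independent of the rest. The appendix supplies
the periodic caustics from which we start.

\section{Basic identities}\label{sec:basic}

In Sections~\ref{sec:basic}--\ref{sec:newton}, positive constants $c,C$ depend
only on $h_0$, its caustic, $h_1$ and $N$. Let $0<\lambda\le1$ and
$\Pi_r=\{|\Im s|\le r\}$. We use the following conventions.
\begin{enumerate}
\item Functions on $\Pi_r$ are continuous, holomorphic in the interior, and
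real on $\R$.
\item A \emph{chain} is a sequence of functions on $\Pi_r$ satisfying
\eqref{eq:chain}. We write $\psi_j=(\phi_j+\phi_{j+1})/2$ and
$\delta_j=(\phi_{j+1}-\phi_j)/2$.
\item A \emph{field} is a sequence $v$ with $v_{j+q}(s)=v_j(s+\lambda)$. We set
\[
  \|v\|_{r,n}=\max_{0\le j<q}\ \sup_{s\in\Pi_r}e^{n|\Re s|}|v_j(s)|.
\]
\end{enumerate}
For example, $\phi'$ and $E(h,\phi)$ are fields. For $0<d<r\le1$ and $l,n\le3$,
Cauchy's estimate gives $\|v^{(l)}\|_{r-d,n}\le Cd^{-l}\|v\|_{r,n}$. Summing
geometric series, for $1\le n\le3$ and $0\le j<q$ we obtain
\begin{equation}\label{eq:sums}
\begin{aligned}
  \sum_{i\in\Z}|v_i(s)|&\le C\lambda^{-1}\|v\|_{r,n},\\
  \sum_{\pm(i-j)\ge0}|v_i(s)|&\le C\lambda^{-1}e^{-n|\Re s|}\|v\|_{r,n}
  \qquad\text{if }\pm\Re s\ge0.
\end{aligned}
\end{equation}

In the next two lemmas, $\phi$ is a chain with $\|\phi'\|_{r,1}<\infty$, and
$h,k$ are $2\pi$-periodic and holomorphic near the closure of
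$\bigcup_j\psi_j(\Pi_r)$. We assume that the sequences $(\phi_j(+\infty))$ and
$(\phi_j(-\infty))$ agree up to a shift of the index and the addition of a
multiple of $2\pi$. Define
\[
  B(h,\phi)=\sum_{j\in\Z}\phi_j'E_j(h,\phi),\qquad
  M_\phi k=\sum_{j\in\Z}S_k(\phi_j,\phi_{j+1}).
\]
The second series, the Melnikov potential, converges when $k$ vanishes at the
points $\psi_j(\pm\infty)$. Both functions are $\lambda$-periodic.

\begin{lem}\label{lem:B}
We have $\int_0^\lambda B(h,\phi)\,ds=0$. If $k$ vanishes at the points
$\psi_j(\pm\infty)$, then $B(k,\phi)=(M_\phi k)'$.
\end{lem}

\begin{proof}
The second formula follows by differentiating term by term. For the first, note
that the integral of $\phi_j'\,\partial_2S_h(\phi_{j-1},\phi_j)$ over $\R$ is
the same for $j=0$ and $j=q$. Hence
\[
  \int_0^\lambda B\,ds=\sum_{j=0}^{q-1}\int_\R\phi_j'E_j\,ds
  =\sum_{j=0}^{q-1}S_h(\phi_j,\phi_{j+1})\Big|_{s=-\infty}^{s=+\infty}.
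\]
The two limit sequences have the same action over a period, so this is zero.
\end{proof}

\begin{lem}[cf.\ \cite{LM}]\label{lem:LM}
Let $v_j=\phi_j'w_j$ and
$a_j=\partial_{12}S_h(\phi_j,\phi_{j+1})\,\phi_j'\phi_{j+1}'$. Then
\[
  \phi_j'\bigl((\partial_\phi E\cdot v)_j-w_jE_j'\bigr)
  =a_j(w_{j+1}-w_j)-a_{j-1}(w_j-w_{j-1}).
\]
\end{lem}

\begin{proof}
We have $E'=\partial_\phi E\cdot\phi'$. Therefore the coefficient of
$\partial E_j/\partial\phi_i$ in the bracket is $\phi_i'(w_i-w_j)$. Only
$i=j\pm1$ contribute, and they give the right hand side.
\end{proof}

\section{Averaging and an approximate separatrix}\label{sec:approx}

Let $h_0,h_1$ be as in Theorem~\ref{thm:main}(2), and put
$h_\eps=h_0+\eps^2h_1$ and $\alpha=2\pi m/q$. The formula
$u^{-1}=\frac1q\sum_{j=0}^{q-1}(g^j-j\alpha)$ defines an analytic circle
diffeomorphism $u$ with $g(u(x))=u(x+\alpha)$. We regard $W$ as a function of
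$x$. It has period $2\pi/q$, and after a translation of $x$ its maximum is at
$0$. Introduce coordinates $(x,y)$ near the caustic by
\begin{equation}\label{eq:coord}
  \phi=u(x),\qquad p=p_0(u(x))+\eps y/u'(x).
\end{equation}
Let $T_\eps$ be the billiard map of $h_\eps$ in these coordinates, and let
$F_\eps=T_\eps^q-(2\pi m,0)$. Write $X_H=(-\partial_yH,\partial_xH)$.

\begin{lem}\label{lem:expansion}
For bounded $y$ and small $\eps$, the map $T_\eps$ is exact symplectic and
jointly analytic in $(x,y,\eps)$, with $T_0(x,y)=(x+\alpha,y)$. Moreover,
\[
  F_\eps=\id+\eps X_{H_0}+O(\eps^2),\qquad H_0=\tfrac12b(x)y^2+W(x),
\]
where $b>0$ is analytic and has period $2\pi/q$.
\end{lem}

\begin{proof}
Let $\Lambda$ be a primitive of $(p_0\circ u)u'$, and put
\[
  L(x,\bar x)=S_{h_\eps}(u(x),u(\bar x))+\Lambda(x)-\Lambda(\bar x).
\]
The map is given by $\eps y=-\partial_1L$, $\eps\bar y=\partial_2L$. Since the
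graph of $p_0$ is invariant for $h_0$, at $\eps=0$ both partial derivatives of
$L$ vanish on $\bar x=x+\alpha$. With $\xi=\bar x-x-\alpha$, we get
\[
  L=\mathrm{const}-\tfrac12a(x)\xi^2+\eps^2w(x)+O(\xi^3)+O(\eps^2\xi),
\]
where $a>0$ by \eqref{eq:A1} and $w(x)=S_{h_1}(u(x),u(x+\alpha))$. The implicit
function theorem gives an analytic solution $\xi=-\eps y/a(x)+O(\eps^2)$. Then
\[
  \bar y-y=\eps^{-1}(\partial_1+\partial_2)L
  =\eps\,\partial_x\Bigl(\frac{y^2}{2a}+w\Bigr)+O(\eps^2).
\]
Composing $q$ times proves the lemma, with
$b(x)=\sum_{j=0}^{q-1}1/a(x+j\alpha)$.
\end{proof}

By \eqref{eq:A2}, the flow of $H_0$ has a separatrix
\begin{equation}\label{eq:pendulum}
  y=Y_0(x):=\sqrt{2(W(0)-W(x))/b(x)},\qquad 0<x<2\pi/q,
\end{equation}
running from the saddle $(2\pi/q,0)$ to the saddle $(0,0)$. Parametrize it as
$\gamma_0(s)=(x_0(s),y_0(s))$, with $x_0(0)=\pi/q$ and with time rescaled so
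that the exponents of the saddles are $\pm1$. Then $-e^{|s|}x_0'(s)$ lies
between two positive constants for $s\in\R$.

The implicit function theorem, applied to $(F_\eps-\id)/\eps$, gives fixed
points $P_-(\eps)$ near $(2\pi/q,0)$ and $P_+(\eps)$ near $(0,0)$. They are
analytic in $\eps$ and locally unique. Since $j\alpha\equiv2\pi/q$ modulo
$2\pi$ for some $j$, they belong to the same orbit of $T_\eps$ on the cylinder.
So they have the same multipliers $e^{\pm\lambda}$, and $\lambda/\eps$ has a
positive limit. This fixes the value of $\lambda$.

\begin{prop}\label{prop:approx}
For every sufficiently small $\rho>0$ and all small $\eps>0$, there are a curve
$\gamma$ and a chain $\phi^0$ on $\Pi_{3\rho}$ with the following properties.
\begin{enumerate}
\item $\gamma(\pm\infty)=P_\pm$, and $\phi^0_j(s)$ is the angle of the line
$T_\eps^j\gamma(s)$ for $0\le j<q$.
\item As $\eps\to0$, uniformly on $\Pi_{3\rho}$ we have $\gamma\to\gamma_0$ and
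$e^{|\Re s|}(\gamma'-\gamma_0')\to0$. The same convergence holds for $\phi^0_j$,
with limit $u(x_0(s)+j\alpha)$, for $0\le j\le q$.
\item $\|E(h_\eps,\phi^0)\|_{3\rho,2}\le C\eps^N$.
\end{enumerate}
\end{prop}

\begin{proof}
We interpolate $F_\eps$ by a flow, as in \cite{Nei,FS}. There is a formal
series $H=\sum_{n\ge0}\eps^nH_n$, with analytic coefficients that are
$2\pi$-periodic in $x$, such that $F_\eps=\exp(\eps X_H)$. Indeed, once
$H_0,\dots,H_{n-1}$ are known, the remaining discrepancy is an exact symplectic
map $\id+\eps^{n+1}X+\cdots$, and so $X=X_{H_n}$ for a periodic $H_n$. As an
operator on functions,
\[
  \eps X_H=\log F_\eps^*=\sum_{n\ge1}\frac{(-1)^{n+1}}{n}(F_\eps^*-1)^n.
\]
This shows that $X_H(P_\pm)=0$ and $\eps DX_H(P_\pm)=\log DF_\eps(P_\pm)$ as
formal series. It also shows that $T_\eps$ preserves $X_H$, so that
$H\circ T_\eps-H$ is constant. The constant is zero because $H\circ F_\eps=H$.
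Therefore $H(P_-)=H(P_+)$.

Truncate $H$ after the term of order $\eps^{N-1}$. The three identities at
$P_\pm$ then hold up to errors $O(\eps^N)$ in the $2$-jet of the Hamiltonian.
By Hermite interpolation at these two points, we can add a polynomial of
bounded degree with coefficients $O(\eps^N)$ so that they hold exactly. Call
the result $\hat H$, and let $\Phi$ be its time-$\eps$ map. On a fixed complex
neighborhood of the closure of the arc \eqref{eq:pendulum}, the difference
$F_\eps-\Phi$ is $O(\eps^N)$. It vanishes at $P_\pm$ together with its
differential. Hence
\begin{equation}\label{eq:Phi}
  |F_\eps(z)-\Phi(z)|\le C\eps^N\min_\pm|z-P_\pm|^2.
\end{equation}

The saddles $P_\pm$ lie on one level of $\hat H$, so they are joined by an
orbit close to \eqref{eq:pendulum}. Parametrize this orbit as $\gamma(s)$, with
first coordinate $\pi/q$ at $s=0$ and with
$\Phi(\gamma(s))=\gamma(s+\lambda)$. Near $P_\pm$ it is a holomorphic function
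of $e^{\mp s}$ on a fixed disc, by Poincar\'e's parametrization of the
invariant manifolds of a saddle. These functions converge as $\eps\to0$. On
the remaining compact range of $s$ we use continuous dependence of the flow on
the vector field. This gives (2) for $\gamma$ on a fixed strip.

Define $\phi^0$ by (1) and \eqref{eq:chain}. The rest of (2) follows from
Lemma~\ref{lem:expansion}. By \eqref{eq:Phi},
\[
  |F_\eps(\gamma(s))-\gamma(s+\lambda)|\le C\eps^Ne^{-2|\Re s|}.
\]
So $\phi^0_0,\dots,\phi^0_{q+1}$ differ from the angles of the true orbit of
$\gamma(s)$ by $O(\eps^Ne^{-2|\Re s|})$. The true orbit solves \eqref{eq:EL},
and (3) follows.
\end{proof}

\section{Inversion of the Melnikov operator}\label{sec:inverse}

Fix $0<\sigma_0\le1$ such that $h_0,h_1$ are holomorphic near
$\{|\Im z|\le\sigma_0\}$ and $h_0+h_0''$ has no zeros there. For
$\rho\le r\le2\rho$, we call a chain $\phi$ on $\Pi_r$ \emph{admissible} if it
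is $C^3$ up to the boundary and
\[
  \|(\phi-\phi^0)^{(l)}\|_{r,1}\le\lambda,\qquad l=0,1,2,3.
\]
All admissible chains have the same limits as $\phi^0$. The points
$\zeta_j=\psi_j(+\infty)$, $0\le j<q$, are the normal angles at the vertices of
the periodic orbit. Put
\[
  Q(z)=\prod_{j=0}^{q-1}\bigl(1-\cos(z-\zeta_j)\bigr)^2.
\]
Adding a multiple of $Q$ to the table changes neither this orbit nor the
differential of the billiard map along it. Below, $\dist$ is the distance in
$\C/2\pi\Z$.

\begin{lem}\label{lem:geometry}
One can fix $0<\rho\le1/10$ and $0<c_1\le\sigma_0$ so that the following holds
for small $\eps$. Let $\phi$ be admissible on $\Pi_r$, let $s,\tau\in\Pi_r$
with $|\Re\tau|\le1$, and let $0\le j<q$. Then:
\begin{enumerate}
\item $|\Im\psi_j(s)|\le\sigma_0/2$, $|\sin\delta_j(s)|\ge c$,
$|\phi_j'(s)|\ge ce^{-|\Re s|}$, and $\|\phi^{(l)}\|_{r,1}\le C$ for $l=1,2,3$.
\item $\dist(\psi_0(s),\psi_0(\tau))\ge c_1\min(1,|s-\tau|)$, and
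$\dist(\psi_j(s),\psi_0(\tau))\ge c_1$ for $j\ne0$.
\item $|\Im\psi_0(\tau)|\ge c_1|\Im\tau|$ and $|Q(\psi_0(\tau))|\ge c$.
\item $|Q(\psi_j(s))|+|Q'(\psi_j(s))|\le Ce^{-3|\Re s|}$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) follows from Proposition~\ref{prop:approx}(2) and Cauchy's estimate,
if $\rho$ is small. It gives $|\psi_j(s)-\psi_j(\pm\infty)|\le Ce^{-|\Re s|}$
for $\pm\Re s\ge0$, and hence (4).

As $\eps\to0$, the function $\psi_j$ tends to
$\psi_j^*(s)=\psi^*(x_0(s)+j\alpha)$, where
$\psi^*(x)=(u(x)+u(x+\alpha))/2$ is a circle diffeomorphism. The sets
$\psi^*_j(\R)$ are $q$ disjoint open arcs of the circle. So
$\psi_0^*([-1,1])$ is at positive distance from the other arcs and from
$\psi_0^*(\R\setminus(-2,2))$. For small $\rho$ and $\eps$, the point
$\psi_j(s)$ is uniformly close to $\psi^*_j(\Re s)$. This proves (2), except
when $j=0$ and $|\Re s|\le2$. On that rectangle, $\Re\psi_0'\le-c$ for small
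$\rho$ and $\eps$, and the image of $\psi_0$ has diameter at most $2\pi-c$.
This gives the remaining case of (2). It also gives the first part of (3), by
integration along a vertical segment. The second part of (3) follows from (2)
by letting $s\to+\infty$.
\end{proof}

Let $\Sigma$ be the union of the segments $[ir,ir+\lambda]$ and
$[-ir,-ir+\lambda]$, the first oriented to the right and the second to the
left. Put $Z=\psi_0(\Sigma)$. By Lemma~\ref{lem:geometry}, for $0<d<r$ we have
\begin{equation}\label{eq:Z}
  Z\subset\{|\Im z|\ge c_1\rho\},\qquad
  \dist\bigl(\psi_j(\Pi_{r-d}),Z\bigr)\ge c_1d\quad\text{for all }j.
\end{equation}

\begin{prop}\label{prop:inverse}
Let $\eps$ be small, let $\phi$ be admissible on $\Pi_r$, and let $f$ be a
$\lambda$-periodic function on $\Pi_r$. There is a function $\chi$, holomorphic
on $(\C/2\pi\Z)\setminus Z$ and real on $\R$, such that $M_\phi(Q\chi)-f$ is
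constant in the interior of $\Pi_r$, and
\[
  |\chi(z)|\le\frac{C\lambda\sup|f|}{\dist(z,Z)}\qquad\text{for }|\Im z|\le2.
\]
\end{prop}

\begin{proof}
For $\tau\in\Sigma$ define
\[
  \chi_\tau(z)=\frac{\psi_0'(\tau)}{4\,Q(\psi_0(\tau))\sin\delta_0(\tau)}
  \cot\frac{z-\psi_0(\tau)}{2},\qquad
  \cC f(z)=\frac1{2\pi i}\int_\Sigma f(\tau)\chi_\tau(z)\,d\tau.
\]
The function $\cC f$ is holomorphic off $Z$ and satisfies the stated bound. It
is real on $\R$, because complex conjugation maps $\Sigma$ to itself with the
opposite orientation. For $s$ in the interior of $\Pi_r$,
\[
  M_\phi(Q\,\cC f)(s)=\frac1{2\pi i}\int_\Sigma f(\tau)
  \sum_{n\in\Z}G(\tau,s+n\lambda)\,d\tau,
\]
where
\[
  G(\tau,s)=\sum_{j=0}^{q-1}2\,Q(\psi_j(s))\,\chi_\tau(\psi_j(s))
  \sin\delta_j(s).
\]

We claim that $R(\tau,s)=G(\tau,s)-1/\sinh(s-\tau)$ has no pole in $\Pi_r$, and
\begin{equation}\label{eq:R}
  |R(\tau,s)|+|\partial_sR(\tau,s)|\le Ce^{-|\Re s|},\qquad s\in\Pi_r.
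\end{equation}
By Lemma~\ref{lem:geometry}, this is clear for $|s-\tau|\ge1$, and the terms of
$G$ with $j\ne0$ satisfy the bound everywhere. For $|s-\tau|\le1$, write
\[
  \psi_0(s)-\psi_0(\tau)=(s-\tau)D(s),\qquad
  D(s)=\int_0^1\psi_0'(\tau+t(s-\tau))\,dt.
\]
Here $|D|\ge c_1$, and $D$ has two bounded derivatives. So the term $j=0$ has
the form $A(s)/(s-\tau)$, where $A$ has two bounded derivatives. Our
normalization of $\chi_\tau$ gives $A(\tau)=1$. Thus $(A(s)-1)/(s-\tau)$ and
its derivative are bounded, and the claim follows.

The term $1/\sinh$ reproduces $f$. Indeed, by periodicity and Cauchy's formula,
\[
  \frac1{2\pi i}\int_\Sigma\sum_{n\in\Z}
  \frac{f(\tau)\,d\tau}{\sinh(s+n\lambda-\tau)}
  =\frac1{2\pi i}\Bigl(\int_{\R-ir}-\int_{\R+ir}\Bigr)
  \frac{f(\tau)\,d\tau}{\sinh(\tau-s)}=f(s).
\]
Hence $M_\phi(Q\,\cC f)=f+\cR f$, where $\cR$ is the operator with kernel
$\frac1{2\pi i}\sum_nR(\tau,s+n\lambda)$. Comparing a Riemann sum with the
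integral and using \eqref{eq:R}, we get
\[
  \Bigl|\sum_{n\in\Z}R(\tau,s+n\lambda)
  -\frac1\lambda\int_{\R+i\Im s}R(\tau,t)\,dt\Bigr|\le C.
\]
The integral does not depend on $s$, by Cauchy's theorem, and $\Sigma$ has
length $2\lambda$. Therefore $\cR_0f=\cR f-(\cR f)(0)$ defines an operator of
norm at most $C\lambda$ on the space of $\lambda$-periodic functions on
$\Pi_r$, with the supremum norm. For small $\eps$ we can take
$\chi=\cC(1+\cR_0)^{-1}f$.
\end{proof}

\section{Newton iteration and proof of Theorem~\ref{thm:main}}
\label{sec:newton}

Put $\sigma=c_1\rho/2$. We prove the following correction theorem.

\begin{thm}\label{thm:newton}
For small $\eps$ there are $h\in\cA_\sigma$ and an admissible chain $\phi$ on
$\Pi_\rho$ such that $E(h,\phi)=0$ for real $s$, the difference $h-h_\eps$
vanishes to fourth order at each $\zeta_j$, and
\[
  \|h-h_\eps\|_\sigma\le C\eps^N,\qquad
  \|(\phi-\phi^0)^{(l)}\|_{\rho,1}\le C\eps^{N-2}\quad(0\le l\le3).
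\]
\end{thm}

We call $(h,\phi,U)$ a \emph{state of type $(r,d)$} if:
\begin{itemize}
\item $\phi$ is admissible on $\Pi_r$;
\item $U$ is an open subset of $\{|\Im z|<\sigma_0\}/2\pi\Z$ that contains
$\{|\Im z|<\sigma\}$ and the open $c_1d$-neighborhood of
$\bigcup_j\psi_j(\Pi_r)$;
\item $h$ is holomorphic on $U$, real on $\R$, and
$\|h-h_\eps\|_{C^3(U)}\le\lambda$.
\end{itemize}

\begin{lem}[Iteration step]\label{lem:step}
Let $\eps$ be small, $d\le\rho/4$ and $r-2d\ge\rho$. Let $(h,\phi,U)$ be a
state of type $(r,d)$ with
\[
  \eta:=\|E(h,\phi)\|_{r,2}\le\lambda^4d^5.
\]
Then there are an open set $U_+\subset U$, a function $k=Q\chi$ with $\chi$
holomorphic on $U_+$, and a field $v$, such that
\[
  \|k\|_{C^3(U_+)}\le Cd^{-4}\eta,\qquad
  \|v^{(l)}\|_{r-2d,1}\le C\lambda^{-2}d^{-5}\eta\quad(0\le l\le3),
\]
\[
  \|E(h+k,\phi+v)\|_{r-2d,2}\le C\lambda^{-4}d^{-5}\eta^2.
\]
The set $U_+$ satisfies the second condition above for the chain $\phi+v$ and
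the type $(r-2d,d/2)$.
\end{lem}

\begin{proof}
We first change the table. By \eqref{eq:sums} and Lemma~\ref{lem:B}, the
function $-B(h,\phi)$ has a $\lambda$-periodic primitive $f$ on $\Pi_r$ with
$\sup|f|\le C\lambda^{-1}\eta$. Let $\chi$ be given by
Proposition~\ref{prop:inverse}, and put
\[
  k=Q\chi,\qquad U_+=\{z\in U:\dist(z,Z)>c_1d/4\}.
\]
We have $|\chi|\le C\eta/\dist(\cdot,Z)$, so Cauchy's estimate gives the bound
for $k$. By \eqref{eq:Z}, the set $U_+$ contains $\{|\Im z|<\sigma\}$ and the
open $\frac34c_1d$-neighborhood of $\bigcup_j\psi_j(\Pi_{r-d})$.

Let $\hat E=E(h+k,\phi)=E(h,\phi)+E(k,\phi)$. The last term involves only $k$
and $k'$ at the points $\psi_j$. Lemma~\ref{lem:geometry}(4) and
Lemma~\ref{lem:B} give
\begin{equation}\label{eq:hatE}
  \|\hat E\|_{r-d,2}\le Cd^{-2}\eta,\qquad
  \sum_{j\in\Z}\phi_j'\hat E_j=B(h,\phi)+f'=0.
\end{equation}

We now change the chain. Let $a_j$ be as in Lemma~\ref{lem:LM}, for the table
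$h+k$. Since $h+k$ is $C^2$-close to $h_0$ on $U_+$,
Lemma~\ref{lem:geometry}(1) gives $|a_j(s)|\ge ce^{-2|\Re s|}$ on $\Pi_{r-d}$
for $0\le j<q$. Define fields
\[
  b_j=-\sum_{i\le j}\phi_i'\hat E_i=\sum_{i>j}\phi_i'\hat E_i,\qquad
  w_j=\sum_{i<j}\frac{b_i}{a_i},\qquad v_j=\phi_j'w_j.
\]
The two formulas for $b_j$ agree by \eqref{eq:hatE}. We use the first for
$\Re s\le0$ and the second for $\Re s\ge0$. Then \eqref{eq:sums} gives
\[
  \|b\|_{r-d,3}\le C\lambda^{-1}d^{-2}\eta,\qquad
  \|w\|_{r-d,0}+\|v\|_{r-d,1}\le C\lambda^{-2}d^{-2}\eta.
\]
The bounds on the derivatives of $v$ follow from Cauchy's estimate.

By the assumption on $\eta$, we have $|v_j|\le C\lambda^2d^3<c_1d/4$ on
$\Pi_{r-d}$. This proves the assertion about $U_+$. It also shows that
$E(h+k,\phi+tv)$ is defined on $\Pi_{r-d}$ for $0\le t\le1$, and involves only
values of $h+k$ in $U_+$, where its first three derivatives are bounded.
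Lemma~\ref{lem:LM} gives
\[
  \hat E+\partial_\phi E(h+k,\phi)\cdot v=w\hat E'.
\]
By Taylor's formula,
\[
  \|E(h+k,\phi+v)\|_{r-2d,2}
  \le\|w\|_{r-d,0}\|\hat E'\|_{r-2d,2}+C\|v\|_{r-d,1}^2
  \le C\lambda^{-4}d^{-5}\eta^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:newton}]
Put $r_0=2\rho$, $d_n=2^{-n-2}\rho$ and $r_{n+1}=r_n-2d_n$, so that
$r_n\to\rho$. The triple $(h_\eps,\phi^0,\{|\Im z|<\sigma_0\})$ is a state of
type $(r_0,d_0)$. Since $N\ge6$, its error satisfies
$\eta_0\le C\eps^N\le\lambda^5$ for small $\eps$.

Suppose that we have reached a state of type $(r_n,d_n)$, and that
$\eta_i\le2^{-6i}\eta_0$ for all $i\le n$. Then $\eta_n\le\lambda^4d_n^5$ for
small $\eps$, so Lemma~\ref{lem:step} applies. It gives
\[
  \eta_{n+1}\le C\lambda^{-4}2^{5n}\eta_n^2\le C\lambda\eta_n\le2^{-6}\eta_n.
\]
The corrections to the table and to the chain at step $i$ have norms at most
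$C2^{-2i}\eta_0$ and $C\lambda^{-2}2^{-i}\eta_0$. Their sums over $i\le n$ are
smaller than $\lambda$, so the new triple is a state of type
$(r_{n+1},d_{n+1})$. The induction therefore continues for all $n$. The tables
converge in $\cA_\sigma$, the chains converge on $\Pi_\rho$ with three
derivatives, and the limit has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Part (2).} Let $h,\phi$ be given by Theorem~\ref{thm:newton}. For small
$\eps$, the function $h$ satisfies \eqref{eq:A1}. Let $\tilde T$ be its
billiard map in the coordinates \eqref{eq:coord}, and let
$\tilde F=\tilde T^q-(2\pi m,0)$. On bounded real sets,
$\tilde T-T_\eps=O(\eps^{N-1})$ in $C^2$. The points $P_\pm$ still belong to
one periodic orbit, with multipliers $e^{\pm\lambda}$.

For real $s$, let $\tilde\gamma(s)=(x(s),y(s))$ be the line
$(\phi_0,-\partial_1S_h(\phi_0,\phi_1))$ in the coordinates \eqref{eq:coord}.
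Since $E(h,\phi)=0$, we have
\[
  \tilde F(\tilde\gamma(s))=\tilde\gamma(s+\lambda),\qquad
  \tilde\gamma(\pm\infty)=P_\pm.
\]
So $\tilde\gamma(\R)$ is a common branch of the unstable manifold of $P_-$ and
the stable manifold of $P_+$. The curve $\gamma$ is obtained from
$(h_\eps,\phi^0)$ by the same formula. Hence $\tilde\gamma-\gamma$ and its
first two derivatives are $O(\eps^{N-3}e^{-|s|})$. By
Proposition~\ref{prop:approx}(2),
\begin{equation}\label{eq:gammabounds}
  x'(s)\le-ce^{-|s|},\qquad
  |\tilde\gamma'(s)|+|\tilde\gamma''(s)|\le Ce^{-|s|}.
\end{equation}
Thus the branch is a graph $y=Y(x)$, and its slope $y'(s)/x'(s)$ converges to
$Y_0'(x_0(s))$ uniformly in $s$ as $\eps\to0$.

To prove convexity we need a bound on $Y''$ up to the saddles. Let
$J=\det(\tilde\gamma',\tilde\gamma'')=(x')^3\,Y''$. Since $\tilde F$ preserves
area and $D^2\tilde F=O(\eps)$,
\[
  J(s+\lambda)-J(s)
  =\det\bigl(D\tilde F\,\tilde\gamma',\,
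  D^2\tilde F(\tilde\gamma',\tilde\gamma')\bigr)=O(\eps e^{-3|s|}).
\]
Also $J(\pm\infty)=0$. Summing from $+\infty$ when $s\ge0$, and from $-\infty$
when $s\le0$, we obtain $|J(s)|\le Ce^{-3|s|}$. By \eqref{eq:gammabounds},
$|Y''|\le C$.

The maps $\tilde T^j$, $0\le j<q$, are $O(\eps)$-close in $C^2$ to
translations. So the closures of the $q$ images of the branch form an invariant
graph $y=Y(x)$ over the whole circle. The function $Y$ is continuous, is
analytic between the periodic points, and is bounded there with two derivatives
uniformly in $\eps$. By \eqref{eq:pendulum}, at each periodic point $Y'$ jumps
by
\[
  2\sqrt{-W''(0)/b(0)}+o(1)>0.
\]
In the original coordinates this is the graph of
$p=p_0+\eps\,(Y/u')\circ u^{-1}$. Between the periodic points we have
$p+p''=p_0+p_0''+O(\eps)>0$, and at each of them $p'$ has a positive jump.
Hence $p+p''$ is a positive measure with $q$ atoms, and $p$ is the support
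function of a convex body. This body is close to the original caustic, so it
lies inside the table and has non-empty interior. The atoms give its $q$
segments. This proves (2).

\emph{Part (1).} Let $\mathcal U$ be a non-empty open set of analytic tables.
By Proposition~\ref{prop:dense}, it contains a table $h_0$ with a periodic
caustic. Define an analytic function $h_1$ by
\[
  h_1\Bigl(\frac{u(x)+u(x+\alpha)}2\Bigr)
  =\frac{\cos qx}{2q\sin\bigl((u(x+\alpha)-u(x))/2\bigr)}.
\]
Then $W=\cos qx$, so \eqref{eq:A2} holds. The tables given by (2) converge to
$h_0$ in a fixed space $\cA_\sigma$ as $\eps\to0$, so they belong to
$\mathcal U$ for small $\eps$. The last statement of (1) follows because
analytic tables are $C^\infty$-dense among smooth ones.
\end{proof}

\begin{prop}\label{prop:corner}
Suppose that a convex caustic of an analytic table has rational rotation number
$m/q$, and that all periodic orbits of its supporting lines are hyperbolic.
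Then the caustic has no corners.
\end{prop}

\begin{proof}
Let $T$ be the billiard map. The periodic points divide the invariant graph
into finitely many arcs. Each arc is a branch of an unstable manifold, so it is
an analytic curve invariant under $T^q$. If $O$ is a corner, the analytic
function $p-O\cdot\mathbf n(\phi)$ vanishes on a piece of one arc, and hence on
the whole arc. By analyticity again, the circle of all oriented lines through
$O$ is invariant under $T^q$. All these lines therefore have rotation number
$m/q$. Reversing a line changes its rotation number to $1-m/q$, so $m/q=1/2$.
This is impossible for a caustic with non-empty interior
(\cite[Section 2]{AB}).
\end{proof}

\section{Arcs of constant length and proof of Theorem~\ref{thm:arc}}
\label{sec:arc}

Identify the plane with $\C$. Let $\gamma(s)$ be a closed analytic convex curve
of length $2\pi$, with $\gamma'=e^{i\theta}$ and $\kappa=\theta'>0$. Fix
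$\ell>0$, and let the subscript $\pm$ denote evaluation at $s\pm\ell$. Suppose
that $\beta=\theta_+-\theta_-<\pi$. The tangent lines at $\gamma_-$ and
$\gamma_+$ meet at a point
\[
  P(s)=\gamma_-+Ae^{i\theta_-}=\gamma_+-Be^{i\theta_+},\qquad A,B>0.
\]

\begin{lem}\label{lem:mirror}
If $A\kappa_-=B\kappa_+$, then $P$ bounds an analytic table satisfying
\eqref{eq:A1}, and $\gamma$ bounds a convex caustic of this table.
\end{lem}

\begin{proof}
The components of $P'$ along $ie^{i\theta_-}$ and $ie^{i\theta_+}$ are
$A\kappa_->0$ and $-B\kappa_+$. So $P'$ is a positive multiple of
$e^{i(\theta_-+\theta_+)/2}$. This is the law of reflection. It also shows that
$P$ is a regular closed curve with positive curvature and total turning $2\pi$.
The point $\gamma(s)$ lies inside the chord from $P(s-\ell)$ to $P(s+\ell)$, so
$\gamma$ lies inside the table.
\end{proof}

In this situation every arc cut off by two tangents has length $2\ell$. We look
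for $\gamma$ with rotational symmetry of large order $n$. The limiting problem
is an ordinary differential equation.

For $\sigma>0$, let $\cW$ be the Banach algebra of $2\pi$-periodic functions
with norm $\sum_j|\hat v_j|e^{\sigma|j|}$. Let $\cW^1$ be the algebra of
functions $v\in\cW$ with $v'\in\cW$, and let $\cW_0\subset\cW$ consist of the
real even functions with mean $\langle v\rangle=0$. For $v\in\cW_0$ put
$K(v)=e^v/\langle e^v\rangle$, and
\[
  G(v)=v-\nu\,(-\partial^2)^{-1}(K(v)-1)\in\cW_0.
\]

\begin{lem}\label{lem:toda}
For suitable $\nu,\sigma>0$, the map $G$ has a zero $v_*\ne0$ at which $DG$ is
invertible.
\end{lem}

\begin{proof}
Let $y(t;a)$ solve $y''=1-e^y$ with $y(0)=a>0$ and $y'(0)=0$. It is even and
periodic, and its period $T(a)$ is analytic in $a$. As $a\to\infty$, the
maximal speed tends to infinity while $y''\le1$, so $T(a)\to\infty$. Choose $a$
with $T'(a)\ne0$, and put $\nu=(T(a)/2\pi)^2$ and $Y(t)=y(\sqrt\nu\,t;a)$. Then
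$-Y''=\nu(e^Y-1)$ and $\langle e^Y\rangle=1$. So $v_*=Y-\langle Y\rangle$ is a
zero of $G$, and it belongs to $\cW_0$ for small $\sigma$.

The operator $DG(v_*)$ is the identity plus a compact operator. If $w$ is in
its kernel, then $w-\langle e^Yw\rangle$ is an even periodic solution of the
linearized equation. It is therefore a multiple of
$\partial_ay(\sqrt\nu\,t;a)$. Differentiating $y'(T(a);a)=0$ gives
$\partial_ay'(T(a);a)=(e^a-1)T'(a)\ne0$, so this function is not periodic.
Hence $w$ is constant, and $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arc}]
For large $n$ put
\[
  r=\lfloor\pi\nu n\rfloor,\qquad \omega=\frac1{r+\sqrt2},\qquad
  \tau=-\pi\omega,\qquad \ell=\frac{\tau+2\pi\lfloor n/8\rfloor}{n}.
\]
Then $n\ell\equiv\tau$ modulo $2\pi$, $\ell\to\pi/4$ and $n\tau\to-1/\nu$. As in
Herman's work (\cite{Her}), a shift of constant type will cost only one
derivative.

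Let $j\ge1$, and let $l$ be the integer nearest to $j\omega$. If $l=0$, then
$|\sin j\tau|\ge2j\omega$. Otherwise $l\le2j\omega$, and
\[
  |\sin j\tau|\ge2\omega\,|j-lr-l\sqrt2|\ge\frac{\omega}{2l}\ge\frac1{4j}.
\]
In both cases $|\tau/(j\sin j\tau)|\le2j^{-2}+4|\tau|$. For fixed $j$ this
quotient tends to $j^{-2}$. Therefore, as $n\to\infty$,
\begin{equation}\label{eq:multiplier}
  \sup_{j\ge1}\Bigl|\frac{\tau}{j\sin j\tau}\Bigr|\le C,\qquad
  \sup_{j\ge1}\Bigl|\frac{\tau\cos j\tau}{j\sin j\tau}-\frac1{j^2}\Bigr|\to0.
\end{equation}

For $v\in\cW_0$ near $v_*$, let $\Theta\in\cW^1$ be the odd primitive of
$K(v)-1$. Put $t=ns$ and $\theta(s)=s+\Theta(t)/n$. Write
$e^{i\Theta/n}=\sum_jc_je^{ijt}$. The function $e^{i\theta}$ has mean zero, so
it is the derivative of a closed convex curve $\gamma$, with curvature
$K(v)(t)$. We have $\beta=2\ell+O(1/n)<\pi$. The condition of
Lemma~\ref{lem:mirror} becomes
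\begin{equation}\label{eq:v}
  v(t+\tau)-v(t-\tau)=\log(A/B).
\end{equation}
The right hand side is a $2\pi$-periodic function of $t$. It is odd, because
$\theta$ is odd, so that the reflection $s\mapsto-s$ exchanges $A$ and $B$.

The following remainders are measured in $\cW^1$. Since
$\langle\Theta\rangle=0$, we have $c_0=1+O(n^{-2})$, and
$e^{i\Theta/n}-c_0=O(n^{-1})$. Hence
\[
  e^{-is}(\gamma_+-\gamma_-)
  =\sum_jc_je^{ijt}\,\frac{2\sin(\ell+j\tau)}{1+jn}=2\sin\ell+O(n^{-2}).
\]
From $\gamma_+-\gamma_-=Ae^{i\theta_-}+Be^{i\theta_+}$ we obtain
\[
\begin{aligned}
  A\sin\beta&=2\sin\ell\,\sin\bigl(\ell+\Theta(t+\tau)/n\bigr)+O(n^{-2}),\\
  B\sin\beta&=2\sin\ell\,\sin\bigl(\ell-\Theta(t-\tau)/n\bigr)+O(n^{-2}),
\end{aligned}
\]
and so
\[
  \log(A/B)=\frac{\cot\ell}{n}\bigl(\Theta(t+\tau)+\Theta(t-\tau)\bigr)+R_n(v),
  \qquad R_n(v)=O(n^{-2}).
\]
These expressions extend holomorphically to a fixed complex neighborhood of
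$v_*$, with the same bounds. So $DR_n=O(n^{-2})$ as well.

Dividing the Fourier coefficients by $2i\sin j\tau$, we rewrite \eqref{eq:v} as
$G_n(v)=0$, where for $j\ne0$
\[
  \widehat{G_n(v)}_j=\hat v_j
  +\frac{\cot\ell}{n\tau}\cdot\frac{\tau\cos j\tau}{j\sin j\tau}\,
  \widehat{K(v)}_j
  -\frac{\widehat{R_n(v)}_j}{2i\sin j\tau}.
\]
By \eqref{eq:multiplier}, the last term has norm at most
$C|\tau|^{-1}n^{-2}=O(1/n)$ in $\cW_0$, and the same holds for its derivative
in $v$. Thus $G_n\to G$ in $C^1$ on a neighborhood of $v_*$ in $\cW_0$. By
Lemma~\ref{lem:toda} and the implicit function theorem, $G_n$ has a zero
$v_n\ne0$ for large $n$. The corresponding curve $\gamma$ is analytic and is
not a circle.

Lemma~\ref{lem:mirror} provides the table. Suppose that it were a disc. Then
the distance from its center to a tangent line of $\gamma$ would be invariant
under the shift $s\mapsto s+2\ell$. Since $\ell/\pi$ is irrational, this
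distance would be constant, and $\gamma$ would be a circle. So the table is not
a disc.
\end{proof}

\appendix

\section{Periodic caustics near the boundary}

We use the following result of Kaloshin and Zhang.

\begin{thm}[{\cite[Theorem 1.1(1)]{KZ}}]\label{thm:KZ}
Let $\Gamma:\R/\Z\to\R^2$ be an analytic regular parametrization of a convex
curve of positive curvature. There are $\sigma,C>0$ with the following
property. For every large $q$ there is an analytic boundary $\Gamma_q$, with
$|\Gamma_q-\Gamma|\le Ce^{-q/C}$ on the strip of width $\sigma$, and an
orientation preserving circle homeomorphism $u_q$, such that
$(\Gamma_q(u_q(t+j/q)))_{j\in\Z}$ is a billiard orbit for every $t$.
\end{thm}

\begin{prop}\label{prop:dense}
Tables with a periodic caustic are dense in the space of analytic tables.
\end{prop}

\begin{proof}
Let $h$ be an analytic table, and let $h^{(q)}$ be the support function of the
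curve $\Gamma_q$ given by Theorem~\ref{thm:KZ}. The normal angle of $\Gamma_q$
converges to that of $\Gamma$ on a complex strip, and is invertible on a
smaller one. So $h^{(q)}\to h$ in some $\cA_{\sigma'}$. We check that for large
$q$ the periodic orbits of Theorem~\ref{thm:KZ} are tangent to a periodic
caustic.

In Lazutkin's coordinates (\cite{Laz}), $x\in\R/\Z$ is an analytic parameter on
the boundary, and $y$ is $\sin(\delta/2)$ times a positive analytic function of
$x$. The billiard map of $h^{(q)}$ takes the form
\[
  (x,y)\mapsto(x+y+y^3f_1(x,y),\ y+y^4f_2(x,y)),
\]
where $f_1,f_2$ are analytic near $y=0$, with $C^2$ bounds independent of $q$.
Each of our orbits has a step of length at most $1/q$ in $x$, and there
$y=O(1/q)$. So $y$ varies by $O(q^{-3})$ along the orbit, and
$qy=1+O(q^{-2})$.

In the variables $(x,Y)$, with $Y=qy$ near $1$, the map is
$(x+Y/q,Y)+O(q^{-3})$ in $C^2$. Its $q$-th iterate is therefore
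$(x+Y,Y)+O(q^{-2})$ in $C^2$. By the implicit function theorem, the points at
which this iterate increases $x$ by $1$ form an analytic graph
$Y=1+O(q^{-2})$, with the error measured in $C^2$. Our orbits pass over every
$x$, so they fill this graph. On it, $\delta$ is an analytic function of $\psi$
that tends to $0$ in $C^2$. The outgoing lines are
\[
  \phi=\psi+\delta,\qquad
  p=h^{(q)}(\psi)\cos\delta+(h^{(q)})'(\psi)\sin\delta.
\]
They form an invariant graph of an analytic function $p_0$, and $p_0\to h$ in
$C^2$. Hence $p_0+p_0''>0$ for large $q$. Finally $p_0<h^{(q)}$, since these
lines cross the table.
\end{proof}

\end{document}
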